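\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Z}{\mathbb{Z}}
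\newcommand{\abs}{\mathrm{abs}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cc}[1]{[\![#1]\!]}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title[Automorphism groups of free pro-$p$ groups]{Free quotients and homological instability of automorphism groups of free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E18, 20F28, 20J06, 20E06}
\keywords{Free pro-$p$ groups, automorphism groups, homological stability, ends}

\begin{document}

\begin{abstract}
We prove that for every prime $p$ and every $n\geq 2$ the outer automorphism group of the free pro-$p$ group of rank $n$ maps onto a free pro-$p$ group of infinite rank. Thus every countably based pro-$p$ group is one of its quotients. Its torsion-free open subgroups are free products and have infinitely many ends. We also show that homological stability fails in every positive degree for the automorphism groups of free pro-$p$ and free profinite groups, and that for free nilpotent groups no stable range is independent of the nilpotency class.
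\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definition of the groups}

Fix a prime $p$. We write $F_n^{\abs}$ for the abstract free group on $x_1,\dots,x_n$, $F_n$ for its pro-$p$ completion, $\widehat F_n$ for its profinite completion, and $\Nil_{n,c}:=F_n^{\abs}/\gamma_{c+1}F_n^{\abs}$ for the free nilpotent group of class $c$. The free pro-$p$ group of countably infinite rank is $F_\omega:=\varprojlim_r F_r$. Its quotients are exactly the countably based pro-$p$ groups. Free pro-$p$ products are denoted by $\amalg$.

The automorphism groups and outer automorphism groups of $F_n$ and $\widehat F_n$ are countably based profinite groups, and those of $F_n$ are virtually pro-$p$. An automorphism of $F_n$ is \textit{tame} if it lies in the closure of $\Aut(F_n^{\abs})$. It is \textit{decomposable} if it preserves both factors of a non-trivial decomposition $F_n=F'\amalg F''$.

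Following Korenev \cite{Kor}, an infinite pro-$p$ group $G$ has \textit{infinitely many ends} if $H^1(G;\Fp\cc{G})$ is infinite dimensional.

\subsection{Statement of results}

The abstract group $\Aut(F_n^{\abs})$ is finitely generated, and for $n\geq 5$ it has property (T) by \cite{KNO,KKN}, so none of its finite index subgroups maps onto $\Z$. The pro-$p$ version was studied by Lubotzky \cite{Lub}, and Roman'kov \cite{Rom} proved that $\Aut(F_n)$ is not topologically finitely generated when $n\geq 2$. Equivalently, its open pro-$p$ subgroups have infinite elementary abelian quotients. Linear quotients of open subgroups come from actions on relation modules, see \cite{GL} for the abstract case and \cite{BCL} for the profinite one. Our first result determines which pro-$p$ groups are quotients of $\Aut(F_n)$ and of $\Out(F_n)$.

\begin{thma}
Let $p$ be any prime and let $n\geq 2$.
\begin{enumerate}[(i)]
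\item There is a continuous surjection $\Out(F_n)\to F_\omega$ which is trivial on all tame and all decomposable automorphisms. In particular, a pro-$p$ group is a quotient of $\Out(F_n)$ if and only if it is countably based.
\item The group $\Out(F_n)$ has torsion-free open subgroups. Each of them has infinitely many ends and, for every $r\geq1$, is isomorphic to $K_r\amalg F_r$ for some pro-$p$ group $K_r$.
\end{enumerate}
\end{thma}

Part (i) concerns the whole group and not just an open subgroup. This lets us transfer it to free profinite groups and to the (discrete) free nilpotent groups.

\begin{corollary}\label{cor quotients}
Let $n\geq 2$. Every countably based pronilpotent group is a quotient of $\Out(\widehat F_n)$. Every finite nilpotent group is a quotient of $\Out(\Nil_{n,c})$ for all sufficiently large $c$.
\end{corollary}

Our second result concerns the \textit{stabilization maps} $\Aut(F_m)\to\Aut(F_{m+1})$, which extend an automorphism by fixing the new generator. For abstract free groups these maps induce isomorphisms on $H_d$ in a range of the form $m\gtrsim 2d$ by \cite{Hat,HV}, and the stable homology was computed in \cite{Gal}. Szymik \cite{Szy} proved homological stability for $\Aut(\Nil_{m,c})$ for each fixed $c$. This leaves the question of whether stability holds for free pro-$p$ or free profinite groups. It also leaves the question of whether the range for $\Nil_{m,c}$ can be taken independent of $c$, as the extreme cases $GL_m(\Z)$ and $\Aut(F_m^{\abs})$ might suggest. To our knowledge neither had been decided. Both answers are negative, in every positive degree.

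\begin{thmb}
Let $p$ be any prime and let $d,m\geq1$.
\begin{enumerate}[(i)]
\item The kernel of $H^d(\Aut(F_{m+d});\Fp)\to H^d(\Aut(F_m);\Fp)$ is infinite dimensional.
\item The kernel of $H^d(\Aut(\widehat F_{m+d});\Fp)\to H^d(\Aut(\widehat F_m);\Fp)$ is infinite dimensional.
\item The dimension of the kernel of
$$H^d(\Aut(\Nil_{m+d,c});\Fp)\to H^d(\Aut(\Nil_{m,c});\Fp)$$
tends to infinity with $c$.
\end{enumerate}
\end{thmb}

Here and below the cohomology of a profinite group is its continuous cohomology.

\subsection{Overview of the method}\label{section overview}

An automorphism of $F_n$ has a Jacobian matrix with entries in $\Zp\cc{F_n}$. The logarithm of its determinant gives a $\Zp$-valued measure on any open and closed set $U$ of conjugacy classes which contains no $p$-th powers. When $U$ is invariant this defines a crossed homomorphism $\tau:\Out(F_n)\to\Zp\cc{U}$, whose total mass is a homomorphism. Theorem B comes from evaluating these homomorphisms on explicit automorphisms.

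Invariants of this kind are well known. The infinitesimal versions are the trace maps of \cite{Mor,ES} and the divergence of \cite{AT}, and versions for groups in characteristic zero appear in \cite{AT,MS}. Torsion was used in \cite{CFK} to find large abelian quotients of groups of homology cylinders. The integrality that we need is a special case of the integral logarithm of Oliver and Taylor, see \cite[Chapter 6]{Oli}.

The main new point is that $U$ can be chosen so that $\Out(F_n)$ acts on it with \textit{finite stabilizers}, while the total mass of $\tau$ is non-zero modulo $p$. After removing torsion from the group, $\Zp\cc{U}$ becomes a free module, and a crossed homomorphism onto a generator of a free module yields a free factor.

Throughout, subgroups of profinite groups, submodules and products of ideals are understood to be closed, and maps to be continuous. A \textit{crossed homomorphism} satisfies $\delta(gh)=\delta(g)+g\delta(h)$. Its zero set is a subgroup, and
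\begin{equation}\label{eq conj}
\delta(hgh^{-1})=h\delta(g)+(1-hgh^{-1})\delta(h).
\end{equation}
For a profinite space $Y$ we write $\varepsilon$ for the augmentation, or total mass, on $\Fp\cc{Y}$ and on $\Zp\cc{Y}$. For a pro-$p$ group $N$ we write $I_N\subset\Fp\cc{N}$ for the augmentation ideal and $\Phi(N)$ for the Frattini subgroup. Besides Nakayama's lemma we will use the following standard facts.

\begin{enumerate}
\item[(F1)] If a profinite group $G$ acts freely on a profinite space $Y$, then $Y\to G\backslash Y$ has a continuous section \cite[Section 5.6]{RZ}. Hence there is a $G$-equivariant map $Y\to G$, and $\Fp\cc{Y}$ is a free $\Fp\cc{G}$-module.
\item[(F2)] A pro-$p$ group $N$ is free if and only if $I_N$ is projective \cite[Chapter 7]{RZ}. A torsion-free pro-$p$ group with a free open subgroup is free \cite{Ser}.
\item[(F3)] (Jennings--Lazard.) For a pro-$p$ group $N$ let $N_k:=N\cap(1+I_N^k)$. These subgroups have trivial intersection, and $N_k/N_{k+1}$ is generated by the $p^e$-th powers of the iterated commutators of length $k/p^e$ in any generating set of $N$, where $p^e$ divides $k$. See \cite[Chapters 11 and 12]{DDMS} for finite groups; the general case follows by passing to the limit.
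\end{enumerate}

\subsection{Organization of the paper}

Section \ref{section generic} states two splitting results for profinite groups, and Section \ref{section proof} proves them. Section \ref{section jacobians} constructs the crossed homomorphisms and computes some of their values. In Section \ref{section quotients} we find open sets of conjugacy classes with finite stabilizers and deduce Theorem A and Corollary \ref{cor quotients}. Theorem B is proved in Section \ref{section instability}. A computation with derivations of tensor algebras is deferred to the \hyperref[appendix]{Appendix}.

\section{Generic splitting results}\label{section generic}

The first result produces a single free factor.

\begin{theorem}\label{thm split 1}
Let $G$ be a torsion-free pro-$p$ group, let $\delta:G\to\Fp\cc{G}$ be a crossed homomorphism, and let $t\in G$ satisfy $\varepsilon\delta(t)\neq0$. Then $G=K\amalg\overline{\langle t\rangle}\cong K\amalg\Zp$ for some subgroup $K$.
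\end{theorem}

This is a statement in the spirit of Stallings' theorem on ends. For finitely generated pro-$p$ groups, an analogue of Stallings' theorem is the subject of Wingberg's preprint \cite{Win}, and Step 1 of our proof is close to \cite[Theorem 5.7]{Wei}. Our groups are not finitely generated, so we give a complete proof which uses neither paper.

The second result is the form in which we will apply the first.

\begin{theorem}\label{thm split 2}
Let $O$ be a virtually pro-$p$ profinite group acting with finite stabilizers on profinite spaces $U_1,U_2,\dots$. Let $\tau_s:O\to\Zp\cc{U_s}$ be crossed homomorphisms, and suppose that the homomorphisms $\mu_s:=(\varepsilon\tau_s \bmod p):O\to\Fp$ are linearly independent. Then:
\begin{enumerate}[(i)]
\item There is a surjection $O\to F_\omega$ whose kernel contains every element on which all the $\tau_s$ vanish.
\item Every torsion-free open subgroup of $O$ is a pro-$p$ group with infinitely many ends, and has $F_r$ as a free factor for every $r\geq1$.
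\end{enumerate}
\end{theorem}

\section{Proving Theorems \ref{thm split 1} and \ref{thm split 2}}\label{section proof}

\subsection{Proof of Theorem \ref{thm split 1}}

\begin{proof}
Put $\Lambda:=\Fp\cc{G}$. This ring is local, so $\delta(t)$ is a unit. Multiplying $\delta$ on the right by its inverse, we may assume $\delta(t)=1$. Let $N$ be the normal closure of $t$, let $A:=G/N$, and let $\nn:=I_N\Lambda$ be the kernel of $\Lambda\to\Fp\cc{A}$. We will show that $N$ is free and then build a complement to it, one layer at a time.

\textbf{Step 1.} We describe $N$ and its augmentation ideal.

Let $\bar\delta:G\to\Fp\cc{A}$ be the reduction of $\delta$ modulo $\nn$. Its restriction to $N$ is a homomorphism, which is $G$-equivariant by \eqref{eq conj}. The $\Fp\cc{A}$-module $N/\Phi(N)$ is generated by $t$, and $\bar\delta(t)=1$. Hence $\bar\delta$ induces an isomorphism
\begin{equation}\label{eq frattini}
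I_N/I_N^2\cong N/\Phi(N)\xrightarrow{\ \cong\ }\Fp\cc{A}.
\end{equation}
The formula $h-1\mapsto\delta(h)$ defines an $\Fp\cc{N}$-linear map $\partial:I_N\to\Lambda$, which on $N$-coinvariants is \eqref{eq frattini}. By Nakayama's lemma $\partial$ is onto. It splits since $\Lambda$ is free over $\Fp\cc{N}$, so its kernel has trivial coinvariants and vanishes. Thus $\partial$ is an isomorphism, $I_N$ is a free module, and $N$ is a free pro-$p$ group by (F2).

Let $M_k:=I_N^k/I_N^{k+1}$, on which $A$ acts by conjugation. Since $I_N$ is a free module, multiplication $M_{k-1}\hot M_1\to M_k$ is an isomorphism. Also $\partial$ maps $I_N^k$ onto $I_N^{k-1}\Lambda=\nn^{k-1}$. So for $k\geq1$ we have
\begin{equation}\label{eq layers}
\Fp\cc{A^k}\cong M_k\cong\nn^{k-1}/\nn^k .
\end{equation}
These are isomorphisms of $A$-modules, where $A$ acts on $A^k$ by diagonal left translation and on $\nn^{k-1}/\nn^k$ by left multiplication. For the second one, let $u\in I_N^{k-1}$, $h\in N$ and $g\in G$. Then \eqref{eq conj} gives
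$$\partial\big(gu(h-1)g^{-1}\big)=gug^{-1}\,\delta(ghg^{-1})\equiv gu\,\delta(h)\pmod{\nn^k}.$$

\textbf{Step 2.} The group $A$ is torsion-free.

Otherwise there is a subgroup $E\leq G$ containing $N$ with index $p$, and $E$ is free by (F2). Since $\bar\delta|_N$ is onto, we can choose $e\in E\setminus N$ with $\bar\delta(e)=0$. Then $\bar\delta(e^p)=0$, so $e^p\in\Phi(N)$ by \eqref{eq frattini}. On the other hand, the map $E\to E/N\cong\Z/p$ lifts to $\Z/p^2$. The lift restricts to a homomorphism $N\to p\Z/p^2$ which is non-zero on $e^p$, a contradiction.

\textbf{Step 3.} Let $N_k$ be as in (F3), and view $B_k:=N_k/N_{k+1}$ as a submodule of $M_k$ via $h\mapsto h-1$. We show that it is a direct summand.

Let $\Sub_k(A)$ be the set of non-empty subsets of $A$ with at most $k$ elements. It is a profinite space, being the inverse limit of the corresponding sets for the finite quotients of $A$. The stabilizer of such a subset under left translation is finite, so $A$ acts freely on $\Sub_k(A)$ by Step 2. By (F1) we get an equivariant map
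$$\kappa:A^k\longrightarrow\Sub_k(A)\longrightarrow A$$
whose value on a tuple depends only on the set of its entries. If $Z:=\kappa^{-1}(1)$ then $A^k\cong A\times Z$, so $M_k\cong\Fp\cc{A}\hot\Fp\cc{Z}$ with $A$ acting on the first factor.

Apply (F3) to the set of conjugates of $t$. It shows that $B_k$ is the closed span of elements $\ell^{p^e}$, where $\ell$ is an iterated Lie bracket of elements of $A\subset M_1$. Such an element is a finite linear combination of $k$-tuples which all have the same set of entries. It is therefore supported on one fibre of $\kappa$, and so is a translate of an element of $B':=B_k\cap\Fp\cc{Z}$. Thus $B_k=\Fp\cc{A}\hot B'$. Any continuous linear retraction $\Fp\cc{Z}\to B'$ now induces an $A$-equivariant retraction $M_k\to B_k$.

\textbf{Step 4.} We construct subgroups $G=E_1\geq E_2\geq\cdots$ with $E_kN=G$ and $E_k\cap N=N_k$.

Suppose $E_k$ is given. The group $N_k$ acts trivially on $\Lambda/\nn^k$ by left multiplication, so $\Lambda/\nn^k$ is a module over $E_k/N_k\cong A$. Its quotient $\Lambda/\nn^{k-1}$ is an iterated extension of free $\Fp\cc{A}$-modules by \eqref{eq layers}, and hence is projective. So there is an equivariant retraction $\Lambda/\nn^k\to\nn^{k-1}/\nn^k\cong M_k$. Together with Step 3 this gives a crossed homomorphism
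$$E_k\xrightarrow{\ \delta\ }\Lambda/\nn^k\longrightarrow M_k\longrightarrow B_k$$
whose restriction to $N_k$ is the quotient map. Its zero set $E_{k+1}$ is a subgroup with $N_kE_{k+1}=E_k$ and $E_{k+1}\cap N_k=N_{k+1}$, which completes the induction.

By compactness, $K:=\bigcap_kE_k$ satisfies $KN=G$ and $K\cap N=1$.

\textbf{Step 5.} Consider the surjection $K\amalg\Zp\to G$ which is the inclusion on $K$ and sends a generator $z$ of $\Zp$ to $t$. It maps the normal closure $\widetilde N$ of $z$ onto $N$, and it induces an isomorphism on the quotients by these subgroups. The $\Fp\cc{K}$-module $\widetilde N/\Phi(\widetilde N)$ is generated by $z$, whose image is a free generator of $N/\Phi(N)$. Hence $\widetilde N\to N$ is an isomorphism on Frattini quotients. Since $N$ is free this map has a homomorphic section, which is then surjective. So $\widetilde N\cong N$ and $K\amalg\Zp\cong G$.
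\end{proof}

\subsection{Proof of Theorem \ref{thm split 2}}

\begin{proof}
A torsion-free virtually pro-$p$ group is pro-$p$, because its Sylow subgroups at the other primes are finite. Both parts will follow from the next claim.

\begin{claim}
If $O$ is torsion-free, then it has infinitely many ends, has $F_r$ as a free factor for every $r$, and maps onto $F_\omega$.
\end{claim}

\begin{proof}[Proof of Claim]
The actions are now free, so (F1) gives equivariant maps $U_s\to O$. Pushing $\tau_s$ forward and reducing modulo $p$, we get crossed homomorphisms $\delta_s:O\to\Fp\cc{O}$ with $\varepsilon\delta_s=\mu_s$. Hence $H^1(O;\Fp\cc{O})\to H^1(O;\Fp)$ has infinite dimensional image.

Suppose that $O=K_r\amalg F_r$, starting with $K_0=O$. The homomorphisms $O\to\Fp$ which vanish on $K_r$ form a space of dimension $r$, so some $\mu_s$ is non-zero on $K_r$. Compose $\delta_s|_{K_r}$ with the map $\Fp\cc{O}\to\Fp\cc{K_r}$ induced by the retraction. Theorem \ref{thm split 1} applies to the result and gives $K_r=K_{r+1}\amalg\Zp$, so that $O=K_{r+1}\amalg F_{r+1}$. The surjections $O\to F_r$ which kill $K_r$ are compatible, and their limit is a surjection onto $F_\omega$.
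\end{proof}

\textbf{Part (ii).} The homomorphisms $O\to\Fp$ vanishing on a given open subgroup $G$ form a finite dimensional space. Thus infinitely many of the $\mu_s|_G$ are linearly independent, and the Claim applies to $G$ if it is torsion-free.

\textbf{Part (i).} For a normal subgroup $R\leq O$ consider the composites
$$\tau_s^R:O\xrightarrow{\ \tau_s\ }\Zp\cc{U_s}\longrightarrow\Zp\cc{R\backslash U_s}.$$
Their restrictions to $R$ are homomorphisms. Call $R$ \textit{negligible} if all these restrictions vanish. The subgroup generated by all negligible subgroups is again negligible, so there is a largest one, which we denote by $R$. By \eqref{eq conj}, the normal closure of an element on which all the $\tau_s$ vanish is negligible, so such elements lie in $R$.

The $\tau_s^R$ descend to crossed homomorphisms on $G:=O/R$, with the same total masses. Let $R'/R$ be the subgroup of $G$ generated by the elements of finite order. Each $\tau_s^{R'}$ induces a homomorphism from $R'/R$ to a torsion-free group, which must be zero. So $R'$ is negligible, $R'=R$, and $G$ is torsion-free. Finally, the stabilizers in $G$ of points of $R\backslash U_s$ are images of stabilizers in $O$, and so are finite. Hence the Claim applies to $G$.
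\end{proof}

\section{Crossed homomorphisms from Jacobians}\label{section jacobians}

In this section and the next, $n\geq2$ and $F:=F_n$. We write $\Cl(-)$ for the space of conjugacy classes, so that $\Cl(F)=\varprojlim\Cl(P)$ over the finite quotients $P$ of $F$.

\subsection{The logarithm of the determinant}

Let $P$ be a finite $p$-group and let $J\in GL_n(\Zp[P])$. There is a unique element $\Log(J)\in\overline{\mathbb{Q}}_p[\Cl(P)]$ such that
$$\chi_\pi(\Log(J))=\log_p\det\pi(J)$$
for every representation $\pi$ of $P$ over $\overline{\mathbb{Q}}_p$. Here $\chi_\pi$ is the character of $\pi$, and $\log_p$ is the $p$-adic logarithm on units, which kills roots of unity. The map $\Log$ is a continuous homomorphism and is natural for all homomorphisms of finite $p$-groups. The next lemma is the part of the theorem of Oliver and Taylor \cite[Chapter 6]{Oli} that we need, and we recall the argument.

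\begin{lemma}\label{lem integral}
If $C\in\Cl(P)$ is not the class of a $p$-th power, then the coefficient of $C$ in $\Log(J)$ lies in $\Zp$.
\end{lemma}

\begin{proof}
The ring $\Zp[P]$ is local with residue field $\Fp$. So $J$ is a product of elementary matrices and a diagonal matrix, and each unit is a root of unity times $1-a$ with $a$ in the maximal ideal. It therefore suffices to consider $\Log(1-a)$, which is the image of $-\sum_{i\geq1}a^i/i$.

Write $a=\sum_g a_gg$. The coefficient of $C$ in $a^i$ is the sum of the products $a_{g_1}\cdots a_{g_i}$ over the tuples with $g_1\cdots g_i\in C$. Cyclic rotation preserves both this set of tuples and the summands. A tuple fixed by a rotation of order $p$ has product a $p$-th power, so the Sylow $p$-subgroup of $\Z/i$ acts freely. Hence the coefficient lies in $i\Zp$.
\end{proof}

\subsection{Construction of the crossed homomorphisms}

The algebra $\Fp\cc{F}$ is the ring of non-commutative power series in the $X_i:=x_i-1$. Let $I:=I_F$ and $V:=I/I^2$. The associated graded algebra is the tensor algebra $T=T(V)=\bigoplus_kT_k$, whose centre is $\Fp$. Let $L=\bigoplus_kL_k\subset T$ be the Lie subalgebra generated by $V$.

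The \textit{leading term} of $1\neq g\in F$ is the non-zero homogeneous component of $g-1$ of lowest degree. It depends only on the conjugacy class of $g$, and $\Aut(F)$ acts on leading terms through $GL(V)$. Each non-zero element of $L_k$ is the leading term of a product of iterated commutators in $F_n^{\abs}$.

\begin{lemma}\label{lem lie}
Let $0\neq\rho\in L_k$. Then $\rho$ is not a product of two homogeneous elements of positive degree, and every homogeneous $c\in T$ commuting with $\rho$ is a scalar multiple of a power of $\rho$.
\end{lemma}

\begin{proof}
The algebra $T$ is the enveloping algebra of $L$. The associated graded of its Poincar\'e--Birkhoff--Witt filtration is a domain, so the filtration degree is additive on products. Since $\rho$ has filtration degree $1$, the first statement follows.

Let $c\neq0$ have positive degree and satisfy $c\rho=\rho c$. Comparing the two sides as tensors, whichever of $c,\rho$ has smaller degree is a left factor of the other. By the first statement $c=\rho c'$. Then $c'$ commutes with $\rho$, and we conclude by induction.
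\end{proof}

\begin{definition}
For $k\geq2$ and $0\neq\rho\in L_k$, let $U_\rho\subset\Cl(F)$ be the set of classes whose leading term lies in the orbit $GL(V)\rho$. Let $\rk(\rho)$ be the least dimension of a subspace $V'\subset V$ with $\rho\in T(V')$.
\end{definition}

The set $U_\rho$ is $\Out(F)$-invariant. It is open and closed, since it is pulled back from the finite group $P_k:=F/(F\cap(1+I^{k+1}))$. As $g^p-1=(g-1)^p$, Lemma \ref{lem lie} shows that it contains no $p$-th powers.

The Fox derivatives $\partial_j:F\to\Zp\cc{F}$ are the crossed homomorphisms defined by $g-1=\sum_j\partial_j(g)(x_j-1)$. The Jacobian $J_\phi:=(\partial_j\phi(x_i))_{i,j}$ depends continuously on $\phi\in\Aut(F)$ and satisfies the chain rule $J_{\phi\psi}=\phi(J_\psi)J_\phi$. In particular it is invertible.

Let $P$ be a quotient of $F$ by an open characteristic subgroup, large enough to map onto $P_k$. Apply $\Log$ to the image of $J_\phi$ in $GL_n(\Zp[P])$, and keep only the coefficients of the classes in the image of $U_\rho$. These classes are not $p$-th powers in $P$, so the coefficients lie in $\Zp$ by Lemma \ref{lem integral}. The results are compatible as $P$ varies, and so define an element
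$$\tau_\rho(\phi)\in\Zp\cc{U_\rho}.$$
By the chain rule $\tau_\rho$ is a crossed homomorphism. Hence $\mu_\rho:=\varepsilon\tau_\rho\bmod p$ is a homomorphism $\Aut(F)\to\Fp$, and it can be computed in $P_k$.

\begin{proposition}\label{prop vanishing}
\begin{enumerate}[(i)]
\item $\tau_\rho$ vanishes on tame automorphisms, and descends to a crossed homomorphism on $\Out(F)$.
\item Let $F'\leq F$ be generated by fewer than $\rk(\rho)$ of the $x_i$. Then $\tau_\rho$ vanishes on every automorphism which preserves $F'$ and fixes the remaining generators.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Aut(F_n^{\abs})$ is generated by the permutations of the $x_i$, by $x_1\mapsto x_1^{-1}$ and by $x_1\mapsto x_1x_2$. In any representation of $P$ the determinants of their Jacobians are roots of unity. So the zero set of $\tau_\rho$, which is a closed subgroup, contains all tame automorphisms. Inner automorphisms are tame and act trivially on $U_\rho$, which gives (i).

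In (ii) the Jacobian lies in $GL_n(\Zp\cc{F'})$. By naturality its logarithm is supported on the classes of $P$ which meet the image of $F'$. Leading terms of elements of $F'$ lie in $T(V')$ for a subspace with $\dim V'<\rk(\rho)$, so none of these classes comes from $U_\rho$.
\end{proof}

\subsection{Evaluation on explicit automorphisms}

Let $w\in F_n^{\abs}$ have leading term $\rho'\in L_{k'}$ with $k'\geq2$, and let $q$ be the least power of $p$ which is greater than $k'$. For a generator $x\in\{x_1,\dots,x_n\}$ let $\phi_{w,x}$ fix the other generators and send
$$x\longmapsto w\,x^q\,w^{-1}x^{-q}\cdot x .$$
It induces the identity on the abelianization, so it defines an automorphism of $F$ and of each $\Nil_{n,c}$.

\begin{proposition}\label{prop values}
Let $0\neq\rho\in L_k$ with $k\geq2$. Then $\mu_\rho(\phi_{w,x})=0$ if $k<k'$, and $\mu_\rho(\phi_{w,x})=1$ if $\rho=\rho'$.
\end{proposition}

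\begin{proof}
In both cases $k\leq k'$, so in $P_k$ we have $x^q=1$ and $w$ is central. In $\Zp[P_k]$ we then find
$$\partial_j(wx^qw^{-1}x^{-q}x)=(w-1)\partial_j(x^q)+\partial_j(x).$$
Thus the Jacobian becomes diagonal, with one entry $1+(w-1)\nu$, where $\nu:=1+x+\dots+x^{q-1}$, and all other entries $1$. If $k<k'$ then $w=1$ in $P_k$ and we are done.

Suppose $\rho=\rho'$. Since $\nu^2=q\nu$, the logarithm of the Jacobian is the image of
$$\sum_{i\geq1}(-1)^{i-1}\frac{q^{i-1}}{i}(w-1)^i\nu .$$
As $q\geq3$, for $i\geq2$ we have $q^{i-1}>i$, and hence $q^{i-1}/i\in p\Zp$. So modulo $p$ the sum equals $\sum_{a=0}^{q-1}(wx^a-x^a)$.

It remains to see which of these elements lie in $U_\rho$. The element $w$ does and $1$ does not. Lie elements of degree at least $2$ vanish in the symmetric algebra, so the elements of $U_\rho$ map to $1$ in the commutative ring $\Fp[X_1,\dots,X_n]/(X_1,\dots,X_n)^{k+1}$. The image of $x$ in this ring has order exactly $q$. Hence neither $x^a$ nor $wx^a$ lies in $U_\rho$ for $0<a<q$, and the total mass is $1$.
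\end{proof}

\section{Free quotients}\label{section quotients}

\subsection{Conjugacy classes with finite stabilizer}

Fix a basis $a_1,\dots,a_h$ of $L_3$. Since $n\geq2$ we have $h\geq2$.

\begin{definition}
An element $\rho\in L_k$ is full if $\rho=\sum_{i=1}^ha_i\rho_i$ for some linearly independent $\rho_1,\dots,\rho_h\in T_{k-3}$.
\end{definition}

This notion does not depend on the basis and is preserved by $GL(V)$. For example, if $n=2$ then $\big[[X_1,[X_1,X_2]],[X_2,[X_2,X_1]]\big]$ is full.

\begin{lemma}\label{lem full}
There are full elements of arbitrarily large degree. If $\rho$ is full then $\rk(\rho)=n$, and every derivation $D$ of $T$ which raises degrees by $j\geq3$ and kills $\rho$ has the form $[c,-]$ with $c\in T_j$.
\end{lemma}

\begin{proof}
The $a_i$ are linearly independent and have the same degree, so they freely generate a subalgebra of $T$. Let $b:=[a_2,[a_3,\dots,[a_{h-1},a_h]\dots]]$, with $b=a_2$ if $h=2$, and let $\rho:=\ad(a_1)^s(b)$ for $s\geq1$. For each $i\geq2$ the element $b$ contains a word beginning with $a_i$. The expansion of $\rho$ contains the terms $a_1^sb$ and $\pm ba_1^s$, which do not cancel with any others. So all the $\rho_i$ are non-zero. They have distinct multidegrees in $a_1,\dots,a_h$, and hence $\rho$ is full.

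Now let $\rho$ be any full element. If $\rho\in T(V')$ then the independence of the $\rho_i$ gives $L_3\subset V'^{\otimes3}$, which forces $V'=V$. If $D\rho=0$ then
$$\textstyle\sum_iD(a_i)\rho_i=-\sum_ia_iD(\rho_i)\in L_3T .$$
The left side therefore vanishes in $(T_{j+3}/L_3T_j)\otimes T_{k-3}$, so $D(a_i)\in L_3T_j$ for all $i$. Theorem \ref{thm derivations} in the Appendix now gives the result.
\end{proof}

\begin{proposition}\label{prop stabilizers}
If $\rho$ is full then $\Out(F)$ acts on $U_\rho$ with finite stabilizers.
\end{proposition}

\begin{proof}
For $j\geq1$ let $\mathcal A(j)$ be the group of algebra automorphisms of $\Fp\cc{F}$ which are the identity modulo $I^{j+1}$. For $\psi\in\mathcal A(j)$ the map $\psi-\mathrm{id}$ induces a derivation of $T$ raising degrees by $j$. This defines a homomorphism on $\mathcal A(j)$ with kernel $\mathcal A(j+1)$. If $u\in I^j$ has image $c\in T_j$, then conjugation by $1+u$ lies in $\mathcal A(j)$ and gives the derivation $[c,-]$.

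Let $w$ represent a class in $U_\rho$. We may assume that its leading term is $\rho$. The subgroup $\Aut(F)\cap\mathcal A(3)$ is open, so it is enough to prove that any $\phi$ in this subgroup which fixes the class of $w$ is inner. Let $\psi_0$ be a composite of $\phi$ with an inner automorphism such that $\psi_0(w)=w$.

\textbf{Step 1.} The automorphism $\psi_0$ is conjugation by an element of $1+I$.

Let $\mathcal B\leq\mathcal A(1)$ be the group of automorphisms which fix $w$ and agree modulo $\mathcal A(3)$ with conjugation by an element of $1+I$. It contains $\psi_0$. Let $\psi\in\mathcal B\cap\mathcal A(j)$ have derivation $D$. Then $D\rho=0$, and we claim that $D=[c,-]$ for some $c\in T_j$. For $j\geq3$ this is Lemma \ref{lem full}. For $j\leq2$, $D$ is also the derivation of conjugation by some $1+u$, and this conjugation lies in $\mathcal A(j)$. As the centre of $T$ is $\Fp$ we must have $u\in I^j$, which proves the claim.

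By Lemma \ref{lem lie}, either $c=0$ or $c=\lambda\rho^e$ for some $\lambda\in\Fp$ and $e\geq1$. In the second case, conjugation by $1+\lambda(w-1)^e\in1+I^j$ belongs to $\mathcal B$ and also has derivation $D$. So in both cases $\psi$ differs from an element of $\mathcal B\cap\mathcal A(j+1)$ by conjugation by an element of $1+I^j$. Starting from $\psi_0$ and repeating, the product of the conjugating elements converges to some $u\in1+I$, and $\psi_0$ is conjugation by $u$.

\textbf{Step 2.} The element $u$ lies in $F$.

Let $\Delta$ be the coproduct of $\Fp\cc{F}$, so $\Delta(g)=g\otimes g$ for $g\in F$. Since $uFu^{-1}=F$, the element $v:=(u\otimes u)^{-1}\Delta(u)$ commutes with every $g\otimes g$. Suppose $v\neq1$. Then the lowest component $z\in T\otimes T$ of $v-1$ has positive degree and commutes with $X\otimes1+1\otimes X$ for all $X\in V$.

Write $z=\sum_rz_r$ with $z_r\in T_r\otimes T$, and take the largest $r$ with $z_r\neq0$. Then $z_r$ commutes with all $X\otimes1$, so $r=0$. Thus $z=1\otimes z'$ with $z'$ non-zero, central and of positive degree, which is impossible. Hence $\Delta(u)=u\otimes u$. The image of $u$ in each $\Fp[P]$ is then an element of $P$, and so $u\in F$.
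\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}
Choose full elements $\rho_1,\rho_2,\dots$ of strictly increasing degrees, and elements $w_s\in F_n^{\abs}$ with these leading terms. By Proposition \ref{prop values} the matrix $(\mu_{\rho_s}(\phi_{w_{s'},x_n}))_{s,s'}$ is triangular with ones on the diagonal, so the $\mu_{\rho_s}$ are linearly independent. By Propositions \ref{prop vanishing}(i) and \ref{prop stabilizers} we can apply Theorem \ref{thm split 2} to $O=\Out(F)$ and the $\tau_{\rho_s}$.

\textbf{Part (i).} We obtain a surjection $\Out(F)\to F_\omega$ which kills the tame automorphisms. If $F=F'\amalg F''$ then both factors are free, and bases of them together form a basis of $F$. So every decomposable automorphism is conjugate to a product of two automorphisms as in Proposition \ref{prop vanishing}(ii), each involving fewer than $n=\rk(\rho_s)$ generators. It therefore lies in the kernel.

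\textbf{Part (ii).} It only remains to find a torsion-free open subgroup. We use the classical argument of \cite{BT} to show that the kernel of $\Out(F)\to GL_n(\Z/p^2)$ is one.

Suppose that $\phi$ represents a non-trivial element of finite order $e$ in this kernel. It acts trivially on $H:=F/[F,F]$, because the level $p^2$ congruence subgroup of $GL_n(\Zp)$ is torsion-free. Write $\gamma_j$ for the lower central series of $F$. Choose the representative $\phi$ to act trivially on $F/\gamma_{j+1}$ with $j$ as large as possible; a largest $j$ exists since the inner automorphisms form a compact subgroup. Then $g\mapsto\phi(g)g^{-1}$ defines an element $\beta$ outside the image of
$$\ad:\gamma_j/\gamma_{j+1}\longrightarrow\Hom(H,\gamma_{j+1}/\gamma_{j+2}).$$
The Lie algebra $\bigoplus_i\gamma_i/\gamma_{i+1}$ is free over $\Zp$ on $n\geq2$ generators, so these maps $\ad$ are injective, even modulo $p$. Hence $\phi^e$ is conjugation by an element of $\gamma_j$, and $e\beta$ lies in the image of $\ad$. But injectivity modulo $p$ means that the cokernel of $\ad$ is torsion-free, a contradiction.
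\end{proof}

\subsection{Proof of Corollary \ref{cor quotients}}

We need a relative form of Gasch\"utz's lemma \cite{Gas}, which has the usual counting proof.

\begin{lemma}\label{lem gaschutz}
Let $0\leq m\leq n$. Every automorphism $\phi$ of $F_n$ which fixes $x_1,\dots,x_m$ lifts to an automorphism of $\widehat F_n$ which fixes $x_1,\dots,x_m$.
\end{lemma}

\begin{proof}
Let $Q$ be a finite quotient of $\widehat F_n$ and let $Q/M$ be its largest $p$-quotient. We count the lifts to $Q$ of the images of $\phi(x_{m+1}),\dots,\phi(x_n)$ in $Q/M$ which generate $Q$ together with $x_1,\dots,x_m$. By M\"obius inversion in the subgroup lattice their number is $\sum_S\mathrm{M\ddot{o}b}(S,Q)\,|S\cap M|^{n-m}$, where $S$ runs over the subgroups which contain $x_1,\dots,x_m$ and satisfy $SM=Q$. This does not depend on $\phi$, and it is positive for $\phi=\mathrm{id}$. By compactness, $\phi$ lifts to a surjective endomorphism of $\widehat F_n$ fixing $x_1,\dots,x_m$. Finitely generated profinite groups are Hopfian, so this is an automorphism.
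\end{proof}

\begin{proof}[Proof of Corollary \ref{cor quotients}]
A subgroup of a pronilpotent group which maps onto each Sylow factor is the whole group, so we may work at one prime $p$. The first statement then follows from Theorem A and Lemma \ref{lem gaschutz} with $m=0$.

For the second, let $Q$ be a finite $p$-group and let $f:\Aut(F)\to F_\omega\to Q$ be a surjection given by Theorem A. Its kernel contains the tame automorphisms and the decomposable ones $x_1\mapsto x_1^u$ for $u\in\Zp^\times$, so it maps onto $GL_n(\Zp)$. Hence $f$ is still surjective on the subgroup acting trivially on $H$. The automorphisms $x_i\mapsto g_ix_i$ with $g_i\in\gamma_2F_n^{\abs}$ are dense in that subgroup, so their images exhaust $Q$.

The maps $\Aut(F)\to\Aut(F/\gamma_{c+1})$ are onto and their kernels have trivial intersection. So $f$ factors through $\Aut(F/\gamma_{c+1})$ for large $c$. Since $F/\gamma_{c+1}$ is the pro-$p$ completion of $\Nil_{n,c}$, we get a homomorphism $\Out(\Nil_{n,c})\to Q$. It is onto, because the maps $x_i\mapsto g_ix_i$ above define automorphisms of $\Nil_{n,c}$.
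\end{proof}

\section{Homological instability}\label{section instability}

\subsection{Proof of Theorem B}

\begin{proof}
We apply Section \ref{section jacobians} in rank $n=m+d$. For $s\geq1$ and $1\leq l\leq d$ choose a homogeneous Lie element $\rho_{s,l}$ in the variables $X_1,\dots,X_m,X_{m+l}$ with $\rk(\rho_{s,l})=m+1$, in such a way that the degrees increase strictly with $(s,l)$ in the lexicographic order. This is possible by Lemma \ref{lem full} in rank $m+1$. Choose words $w_{s,l}$ in $x_1,\dots,x_m,x_{m+l}$ with these leading terms, and put
$$\mu_{s,l}:=\mu_{\rho_{s,l}},\qquad\phi_{s,l}:=\phi_{w_{s,l},\,x_{m+l}},\qquad\theta_s:=\mu_{s,1}\smile\cdots\smile\mu_{s,d}.$$

\textbf{Part (i).} By Proposition \ref{prop vanishing}(ii) each $\mu_{s,l}$ vanishes on $\Aut(F_m)$. So the classes $\theta_s\in H^d(\Aut(F_{m+d});\Fp)$ lie in the kernel of restriction.

The automorphism $\phi_{s,l}$ moves only $x_{m+l}$, and sends it to a word in $x_1,\dots,x_m$ and $x_{m+l}$. Therefore $\phi_{s,1},\dots,\phi_{s,d}$ commute and define a homomorphism $\iota_s:\Z^d\to\Aut(F_{m+d})$. The value of $\iota_{s'}^*\theta_s$ on the fundamental class of $\Z^d$ is, up to sign,
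$$\det\big(\mu_{s,l}(\phi_{s',l'})\big)_{l,l'} .$$
By Proposition \ref{prop values} this matrix is zero if $s<s'$, and it is triangular with ones on the diagonal if $s=s'$. Hence the $\theta_s$ are linearly independent.

\textbf{Part (ii).} Pull the $\theta_s$ back to $\Aut(\widehat F_{m+d})$. They vanish on $\Aut(\widehat F_m)$. By Lemma \ref{lem gaschutz} in rank $m+1$, each $\phi_{s,l}$ lifts to an automorphism which moves only $x_{m+l}$ and sends it into the subgroup generated by $x_1,\dots,x_m,x_{m+l}$. For fixed $s$ these lifts again commute. So each $\iota_s$ lifts, and the same computation proves independence.

\textbf{Part (iii).} Fix $S\geq1$. For all large $c$, the finitely many $\mu_{s,l}$ with $s\leq S$ factor through $\Aut(F_{m+d}/\gamma_{c+1})$, and so define homomorphisms on $\Aut(\Nil_{m+d,c})$. These vanish on $\Aut(\Nil_{m,c})$, since every automorphism of $F_m/\gamma_{c+1}$ lifts to $F_m$. The formulas for the $\phi_{s,l}$ define automorphisms of $\Nil_{m+d,c}$, which commute for fixed $s$. So the same computation gives $S$ linearly independent classes in the kernel.
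\end{proof}

\section{Appendix}\label{appendix}

Here we prove the statement about derivations used in Lemma \ref{lem full}.

\begin{theorem}\label{thm derivations}
Let $V$ be a vector space of finite dimension $n\geq2$ over any field, and let $D$ be a derivation of $T=T(V)$ which raises degrees by $j\geq3$. If $D(L_3)\subset L_3T$, then there is $c\in T_j$ with $Dv=vc-cv$ for all $v\in V$.
\end{theorem}

\begin{proof}
The hypothesis survives extension of scalars, and the conclusion is the solvability of a linear system. So we may assume that the field is infinite.

\textbf{Step 1.} We show that for any basis $y_1,\dots,y_n$ of $V$ there are $c,d_1,\dots,d_n\in T_j$ such that, for each $a$,
\begin{equation}\label{eq form}
Dy_a=y_ad_a-cy_a,\qquad\text{and }d_a-c\text{ contains no word beginning with }y_a.
\end{equation}

Fix $a\neq b$ and write $x=y_a$, $y=y_b$, $f=Dx$ and $g=Dy$. For $u\in T$ define $u^{(r)}$ by requiring that $x^ru^{(r)}$ is the part of $u$ made of words beginning with $x^r$. No element of $L_3$ involves the word $x^3$, so $(Du)^{(3)}=0$ for all $u\in L_3$. Applying this to
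$$[y,[y,x]]=y^2x-2yxy+xy^2\qquad\text{and}\qquad[x,[x,y]]=x^2y-2xyx+yx^2$$
gives the two equations
\begin{align*}
g^{(3)}yx-2g^{(3)}xy+f^{(3)}y^2+g^{(2)}y&=0,\\
f^{(3)}xy+f^{(2)}y+g^{(1)}-2f^{(3)}yx-2g^{(2)}x+g^{(3)}x^2&=0 .
\end{align*}
The words ending in $x$ in the first equation show that $g^{(3)}=0$, and then $g^{(2)}=-f^{(3)}y$. The second equation becomes
$$g^{(1)}=-c_ay,\qquad\text{where }c_a:=f^{(3)}x+f^{(2)}\in T_{j-1}.$$
Comparing this with the formula for $g^{(2)}$ gives $c_a^{(1)}=f^{(3)}$.

The element $c_a$ does not depend on $b$. Put $c:=\sum_ay_ac_a$. We have shown that $Dy_b+cy_b$ contains no word beginning with $y_a$ for any $a\neq b$, so it equals $y_bd_b$ for some $d_b$. Finally, the identity $f=xd_a-cx$ gives
$$f^{(2)}=d_a^{(1)}-c_a^{(1)}x=d_a^{(1)}-f^{(3)}x .$$
Thus $d_a^{(1)}=c_a=c^{(1)}$, which proves \eqref{eq form}.

\textbf{Step 2.} Every non-zero $v\in V$ belongs to a basis, so Step 1 shows that $Dv\in vT_j+T_jv$. Now fix one basis, let $a\neq b$, and take $v=y_a+\lambda y_b$ with $\lambda\neq0$. By \eqref{eq form},
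$$Dv=vd_a-cv+\lambda y_b(d_b-d_a).$$
So $y_b(d_b-d_a)$ vanishes in $(V/\langle v\rangle)\otimes T_{j-1}\otimes(V/\langle v\rangle)$. Since $y_b\notin\langle v\rangle$, this means that $d_b-d_a\in T_{j-1}v$. Using two different values of $\lambda$ we get $d_a=d_b$. By the second half of \eqref{eq form}, the common value of the $d_a$ is $c$.
\end{proof}

\end{document}
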